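\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Parameter rigidity]{The parameter rigidity problem for smooth families of unimodal maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every family of interval maps which is $C^{20}$-close to the quadratic family, the bifurcation set is a quasisymmetric image of the quadratic one, with a constant close to $1$. It follows that in \emph{every} such family, almost every map with a bounded critical orbit either has its critical point attracted to a cycle or satisfies the Collet--Eckmann condition. This dichotomy was known for analytic families and for a residual set of smooth ones.
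\end{abstract}
\maketitle

\noindent
{\bf Foreword.} The deepest rigidity theorems of one-dimensional dynamics are proved by complex methods, and so at first apply only to analytic maps. Khmelev and Yampolsky \cite{KY} proved such a theorem for critical circle maps, and ended by asking how much of it survives in the smooth category. For circle maps the question was taken up in \cite{GMdM}. For the other main example of universality, the unimodal maps, the passage to smooth maps was made for bounded combinatorics in \cite{dFdMP}.

This paper concerns the same passage in the \emph{parameter} space of unimodal maps, with no restriction on the combinatorics. Lyubich \cite{L2} proved that almost every real quadratic map is regular or stochastic. Avila and Moreira \cite{AM1} replaced ``stochastic'' by the Collet--Eckmann condition. Avila, Lyubich and de~Melo \cite{ALM} carried Lyubich's theorem to analytic families by means of a rigidity statement: the correspondence between the parameter lines of two transversal analytic families is quasisymmetric. Its source is the $\lambda$-lemma, which has no counterpart for smooth families. For those, the dichotomy was obtained on a residual set of families, by approximation and a Baire argument \cite{AM2,AM3}. That argument does not decide the question for a given family. As far as we know it has not been decided on any open set of families, although Jakobson's theorem \cite{J} has long been known to persist under smooth perturbations. We prove:

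\medskip
\noindent
{\bf Main Theorem.} {\sl In every family which is sufficiently $C^{20}$-close to $x^2+t$, the bifurcations occur on a quasisymmetric image of the bifurcation set of the quadratic family. Almost every map of the family with a bounded critical orbit is either regular or Collet--Eckmann.}

\medskip
\noindent
Two limitations should be stated at once. The theorem is perturbative. Also, ``regular'' here means that the critical point is attracted to a periodic orbit, and we allow this orbit to be neutral.

\section{Preliminaries}

\noindent
{\bf Some notations.} We write $z=x+iy$, $D_r=\{|z|<r\}$, and $\HH$ for the upper half-plane with the hyperbolic metric $|dz|/y$. On $\HH$ we use the function
$$u(z)=e^{-\dist(z,i)},$$
where $\dist$ is the hyperbolic distance. It is comparable to $y$ on bounded sets, and to $\Im(-1/z)$ near $\infty$. The letters $C$ and $C^{-1}$ denote large and small universal constants, which may change from line to line. We write $A\sim B$ if $C^{-1}A\le B\le CA$.

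An increasing homeomorphism of $\RR$ is \emph{$K$-quasisymmetric} if it extends to a real-symmetric $K$-quasiconformal homeomorphism of $\CC$.

Set $p_c(z)=z^2+c$. Let $\Theta$ be the set of real $c$ for which $0$ is periodic under $p_c$. Its closure $\overline\Theta\subset[-2,0]$ is the set where the kneading sequence of $p_c$ is not locally constant; this is what we call the bifurcation set. A unimodal map $f$ with critical value $v$ is \emph{Collet--Eckmann} if $|(f^n)'(v)|$ grows exponentially. For the real theory of unimodal maps we refer to \cite{dMvS}.

\subsection{Statements of the results}
Let $F$ be a real $C^{20}$ function on the rectangle $[-4,4]\times[-3,1]$. Set
$$f_t=F(\cdot,t),\qquad \eps=\|F(x,t)-(x^2+t)\|_{C^{20}}.$$
For small $\eps$ each $f_t$ has a single critical point, which is non-degenerate. We call an orbit \emph{bounded} if it never leaves $[-4,4]$.

\begin{thm}\label{rigidity}
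There are universal constants $\eps_0>0$ and $C$ such that if $\eps\le\eps_0$, then there is a $(1+C\eps)$-quasisymmetric map $h:\RR\to\RR$ with the following properties.
\begin{itemize}
\item[(I)] The critical point of $f_t$ is periodic if and only if $t\in h(\Theta)$.
\item[(II)] For every $c\in\overline\Theta$ we have $|h(c)-c|\le C\eps$, and the maps $f_{h(c)}$ and $p_c$ have the same kneading sequence.
\end{itemize}
\end{thm}

\begin{thm}\label{dichotomy}
If $\eps\le\eps_0$, then for Lebesgue almost every $t$ for which the critical orbit of $f_t$ is bounded, either this orbit converges to a periodic orbit or $f_t$ is Collet--Eckmann.
\end{thm}

\noindent
In the second case $f_t$ has an absolutely continuous invariant probability measure. Since $h$ and $h^{-1}$ are H\"older continuous with exponent $1/(1+C\eps)$, we also get:

\begin{cor}
For every $X\subset\overline\Theta$, for instance the set of infinitely renormalizable parameters, the Hausdorff dimensions of $X$ and $h(X)$ differ by at most $C\eps$.
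\end{cor}

\section{Complex extensions of smooth families}

\subsection{Sources}
A \emph{source} is a $C^4$ function $\sigma:\CC\to\CC$ supported in $\overline D_5$ for which
$$\|\sigma\|=\max_{0\le j\le4}\ \sup_{y\neq0}\frac{|\nabla^j\sigma(z)|}{|y|^{8-j}}<\infty.$$
It is \emph{real} if $\sigma(\bar z)=\overline{\sigma(z)}$. Every source is uniquely $\sigma'+i\sigma''$ with $\sigma',\sigma''$ real, and both parts have norm at most $\|\sigma\|$. For $0<\delta\le1$ let $\cS_\delta$ be the Banach space of sources supported in
$$S_\delta=\overline D_5\cap\{|y|\ge\delta\}.$$

Let $\cC\sigma$ be the Cauchy transform, so that $\db\cC\sigma=\sigma$ and $\cC\sigma(\infty)=0$. By the Schauder estimates, $\|\cC\sigma\|_{C^4}\le C\|\sigma\|$; see \cite{AIM} for this and for the other facts on the Cauchy transform and the Beltrami equation used below. If $\|\sigma\|$ is small, then
$$\eta=\eta_\sigma=\mathrm{id}+\cC\sigma$$
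is a diffeomorphism of $\CC$, conformal off the support of $\sigma$. It is real-symmetric when $\sigma$ is real.

\begin{lem}\label{normal form}
After changes of $x$ (depending on $t$) and of $t$ which are $C\eps$-close to the identity in $C^1$, we have
\begin{equation}\label{nf}
f_t(x)=\eta_{\sigma_t}^{-1}(x^2+t)
\end{equation}
for $t\in[-5/2,1/2]$ and $|x^2+t|\le3$. Here $\sigma_t$, $t\in\RR$, are real sources satisfying
\begin{equation}\label{decay}
|\nabla^j\partial_t^k\sigma_t(z)|\le C\eps|y|^{10-j},\qquad j\le4,\quad k\le2 .
\end{equation}
\end{lem}

\begin{proof}
By Taylor's formula at the critical point, $F(x,t)=a(t)+\xi_t(x)^2$, where $a$ and $\xi$ are $C\eps$-close to the identity in $C^{18}$. Take $a$ as the new parameter and conjugate by $\xi_t$. The map becomes $x\mapsto\xi_t(x^2+t)$.

Multiply $\xi_t^{-1}(x)-x$ by a cutoff in $(x,t)$. This gives a function $e_t(x)$ supported in $|x|\le7/2$ and defined for all $t$. Set
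$$E_t(x+iy)=\chi(y)\sum_{j=0}^{10}\frac{(iy)^j}{j!}e_t^{(j)}(x),$$
where $\chi$ is even, is supported in $[-1,1]$, and equals $1$ near $0$. Near the real line $\db E_t=(iy)^{10}e_t^{(11)}(x)/(2\cdot10!)$. Thus $\sigma_t=\db E_t$ satisfies (\ref{decay}), and $E_t=\cC\sigma_t$.
\end{proof}

\noindent
Outside the range described in the lemma, orbits escape both for the original family and for the right-hand side of (\ref{nf}). From now on we take (\ref{nf}) as the definition of $f_t(x)$ for all real $x$ and $t$.

\subsection{Two distortion lemmas}
In this subsection gradients, norms of derivatives and Jacobians are taken in the hyperbolic metric.

\begin{lem}\label{pick}
Let $G:\HH\to\HH$ be univalent, and let $\kappa=\|DG\|$. Then
$$|\nabla\log\kappa|\le2(1-\kappa).$$
If $\kappa\le9/10$ at some point within a universal distance of $i$, then $1-\kappa\ge C^{-1}u^2$ on $\HH$.

If $\varphi$ is univalent on a simply connected hyperbolic domain, then the density $m$ of $|\varphi'|^2dx\,dy$ with respect to the hyperbolic area satisfies $|\nabla\log m|\le4$.
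\end{lem}

\begin{proof}
The first inequality is the invariant form of Pick's inequality $|a_2|\le2|a_1|(1-|a_1|)$ for univalent self-maps $a_1z+a_2z^2+\dots$ of the disk \cite{P}. It shows that $\log((1-\kappa)/\kappa)$ is $2$-Lipschitz, which gives the second claim. The last claim is the invariant form of Bieberbach's inequality.
\end{proof}

\begin{lem}\label{almost isometry}
Let $\nu$ be a Beltrami coefficient on $\HH$ supported in a disk $D_C$, whose Euclidean derivatives of order $j\le3$ are at most $\epsilon y^{8-j}$, with $\epsilon$ small. Then there is a diffeomorphism $\lambda:\HH\to\HH$ with this coefficient which moves points a Euclidean distance at most $C\epsilon$, and whose Jacobian $J_\lambda$ and derivative satisfy
$$\|D\lambda\|\le1+C\epsilon u^2,\qquad|\nabla\log J_\lambda|\le C\epsilon u^2,\qquad u\circ\lambda\sim u .$$
\end{lem}

\begin{proof}
Extend $\nu$ by reflection, and let $\lambda=z+O(1/z)$ be the principal solution. It is real-symmetric, and $\|\lambda-\mathrm{id}\|_{C^3}\le C\epsilon$ by the Schauder estimates.

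The function $\log J_\lambda$ is the logarithm of the Euclidean Jacobian minus $2\log(\Im\lambda/y)$. It is even in $y$, has $C^2$-norm $O(\epsilon)$ on bounded sets, and vanishes on $\RR$ because $\nu$ does. Hence on bounded sets this function and its hyperbolic gradient are $O(\epsilon y^2)$. The same argument in the coordinate $-1/z$ applies near $\infty$, where $\lambda$ is conformal. Finally, $\|D\lambda\|^2=J_\lambda(1+|\nu|)/(1-|\nu|)$, and the claim about $u$ follows from the $C^1$ bound in the two charts.
\end{proof}

\section{The pull-back iteration}

\subsection{Definition and general facts}\label{iteration}
Fix $c\in\Theta$, and let $P\subset[-2,2]$ be the critical cycle of $p_c$. Fix a source $\sigma$ of small norm, not necessarily real, and let $\eta=\eta_\sigma$. Let $X_0$ be an increasing homeomorphism of $\RR$ which fixes $0$ and is the identity outside $[-3,3]$. Define $\tau_n\in\CC$ and $X_{n+1}:\RR\to\CC$ by
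\begin{equation}\label{pullback}
\tau_n=\eta(X_n(c)),\qquad X_{n+1}(x)^2=\eta\big(X_n(p_c(x))\big)-\tau_n .
\end{equation}
We take the continuous odd branch of the root with $X_{n+1}(x)-x\to0$ as $x\to\pm\infty$.

By induction, each $X_n$ is injective, and it depends continuously on $\sigma$, uniformly in $x$. Thus $\Gamma_n=X_n(\RR)$, together with $\infty$, is a Jordan curve. For real $\sigma$ we have $\Gamma_n=\RR$. Put
$$g_n(z)=\eta^{-1}(z^2+\tau_n).$$
Then $g_n\circ X_{n+1}=X_n\circ p_c$. In particular $g_n(\Gamma_{n+1})\subset\Gamma_n$, and the critical value $v_n=X_n(c)$ of $g_n$ lies on $\Gamma_n$.

If $|X_n|\le3$ on $P$, then $|X_{n+1}|^2\le2(3+C\|\sigma\|)\le9$ on $P$. Hence for all $n$,
\begin{equation}\label{escape}
|X_n|\le3\ \text{ on }P,\qquad|\tau_n|\le4,\qquad|g_n(z)|\ge4|z|\ \text{ for }|z|\ge5 .
\end{equation}

For $\sigma=0$, the restriction of (\ref{pullback}) to $P$ is Thurston's algorithm. We use the following two consequences of Thurston's theorem \cite{DH}.
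\begin{itemize}
\item[(T1)] If $c,c'\in\Theta$ and the branched coverings $p_c$ and $p_{c'}$ are Thurston equivalent, then $c=c'$.
\item[(T2)] For $\sigma=0$ and every $X_0$, we have $X_n|_P\to\mathrm{id}$. The identity is a hyperbolic attracting fixed point of the map $X_n|_P\mapsto X_{n+1}|_P$ on complex configurations with $X(0)=0$.
\end{itemize}
Thurston's theorem gives (T2) modulo scaling. The iteration is homogeneous of degree $1/2$, so it also contracts the logarithm of the scale by $1/2$.

\subsection{An explanation of the method of the proof}
We approximate the smooth family by analytic ones, as in Moser's smoothing method \cite{Mo}. At the scale $\delta$ we erase the source in the strip $|y|<\delta$. Passing from $\delta$ to $\delta/2$ then changes the source by $O(\eps\delta^2)$.

Suppose that every parameter of $\Theta$ can be continued holomorphically under \emph{complex} changes of the source of size $C^{-1}\delta$, whatever its period. The $\lambda$-lemma, used as in \cite{ALM}, then shows that one step costs a factor $1+O(\eps\delta)$ in the quasisymmetry constant. The product of these factors over dyadic $\delta$ converges.

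The continuation is produced by (\ref{pullback}). Lifting holomorphic motions in this way is also the basis of \cite{LSvS}. The iteration depends holomorphically on $\sigma$ while the curves $\Gamma_n$ stay in the strip, so we must bound their velocity independently of $n$ and $c$. The $\db$-derivative of the velocity field is a sum of values of the source along a complex orbit. This sum has no pointwise bound, because an orbit may return to the support of the source many times. The main point of the paper is that it is bounded on average. Area transported by the dynamics obeys a Harnack inequality on either side of the curve, and so each visit to a height $y$ forces a fraction $y^{O(1)}$ of the area to escape to infinity.

The comparison of areas by Koebe's theorem is classical for polynomials. The control of asymptotically holomorphic maps in the hyperbolic metric comes from \cite{GSS,CdFvS}.

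\section{Key technical lemma}

Let $\sigma\in\cS_\delta$ and $n\ge1$. We say that the iteration is \emph{thin up to time $n$} if the curves $\Gamma_0,\dots,\Gamma_n$ lie in $\{|y|\le\delta/4\}$. Let $w(z)=|y|^7$ on $S_\delta$ and $w=0$ elsewhere. For $z\in\CC$ and $j<n$ set
$$z_n=z,\qquad z_j=g_j(z_{j+1}),\qquad W_j(z)=\sum_{i=j}^{n-1}w(z_i).$$

\begin{lem}\label{key}
There are universal constants $\eps_1,b>0$ such that the following holds. Suppose that $\sigma\in\cS_\delta$, that $\|\sigma\|\le\eps_1$, and that the iteration is thin up to time $n$. Then there are numbers $\ell_0,\dots,\ell_{n-1}\ge0$ with $\sum\ell_j\le C$ such that, for every measurable $\Phi\ge0$ and every $j<n$,
$$\int_{D_5}e^{bW_j(z)}\,w(z_j)\,\Phi(z_j)\,dx\,dy\le\ell_j\int_{S_\delta}\Phi\,dx\,dy .$$
\end{lem}

\noindent
The constants do not depend on $c$, $X_0$, $n$ or $\delta$.

\begin{proof}
The curves $\Gamma_j$ are piecewise analytic, so they and their preimages have zero area. Let $\Omega_j^\pm$ be the two components of $\CC\setminus\Gamma_j$, labelled so that $\Omega_j^\pm\supset\{\pm y>\delta/4\}$. We describe the constructions on $\Omega_j^+$. Those on $\Omega^-_j$ are their mirror images, and may make some of the maps below anticonformal, which affects no estimate.

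\smallskip
\emph{Step 1. Uniformization.} By Perron's method there is a harmonic function on $\Omega_j^+$ which vanishes on $\Gamma_j$ and lies between $\max(y-\delta/4,0)$ and $y+\delta/4$. It is the imaginary part of a conformal isomorphism $\varrho_j:\Omega_j^+\to\HH$, which we normalize by $\Re\varrho_j(7i)=0$. The interior estimates for the harmonic function $\Im\varrho_j-y$ give, on $\{y\ge\delta\}$,
\begin{equation}\label{rho}
\Im\varrho_j\sim y,\qquad|\varrho_j'-1|\le\tfrac12,\qquad|\varrho_j^{(k)}|\le Cy^{1-k}\quad(k\le4).
\end{equation}
We use $\varrho_j$ to regard $u$ as a function on $\Omega_j^+$. Then $u\sim|y|$ on $S_\delta$.

By (\ref{rho}), the Beltrami coefficient of $\eta\circ\varrho_j^{-1}$ satisfies the hypothesis of Lemma \ref{almost isometry} with $\epsilon=C\eps_1$. Thus $\eta\circ\varrho_j^{-1}=R\circ\lambda$, where $R:\HH\to\eta(\Omega_j^+)$ is conformal.

The map $g_j$ has two inverse branches $\pm\sqrt{\eta-\tau_j}$ on $\Omega_j^+$. The image of each avoids $\Gamma_{j+1}$, so it lies in one of the domains $\Omega_{j+1}^\pm$. In the uniformizing coordinates a branch has the form
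$$G\circ\lambda,\qquad G=\varrho_{j+1}\circ\big(\pm\sqrt{R-\tau_j}\,\big):\HH\to\HH,$$
with $G$ univalent.

Let $\kappa=\|DG\|$, and consider the point $R^{-1}(iY)$ with $Y$ large. The domain $\eta(\Omega_j^+)$ lies between the half-planes $\{y>1\}$ and $\{y>-1\}$, so its hyperbolic density at $iY$ is $(1+o(1))/Y$. The density of $\Omega_{j+1}^\pm$ at $\pm\sqrt{iY-\tau_j}$ is $(1+o(1))\sqrt{2/Y}$. Hence $\kappa=2^{-1/2}+o(1)$ at this point, uniformly as $Y\to\infty$. Fix a large universal $Y$. By (\ref{rho}), the point $R^{-1}(iY)$ is within a universal distance of $i$. Lemmas \ref{pick} and \ref{almost isometry} now give
\begin{equation}\label{slack}
1-\kappa\circ\lambda\ge C^{-1}u^2 .
\end{equation}

\smallskip
\emph{Step 2. An invariant class of measures.} Call a finite measure on $\Omega_j^+\cup\Omega_j^-$ \emph{admissible} if, on each component, its density $m$ with respect to the hyperbolic area is positive and satisfies
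$$|\nabla\log m|\le9/2 .$$
Let $\mm_n=|z\pm2i|^{-4}dx\,dy$ on $\Omega_n^\pm$. It is admissible by Lemma \ref{pick}, applied to $\varphi=1/(z\pm2i)$. Its mass is at most $C$, and it dominates $C^{-1}dx\,dy$ on $D_5$. For a small $a>0$ and $j=n-1,\dots,0$, define
$$\mm_j=e^{au^7}\,(g_j)_*\mm_{j+1}.$$

We claim that all these measures are admissible. The density of $\mm_j$ is a sum of two terms of the form
$$e^{au^7}\cdot J_\lambda\cdot(\kappa\circ\lambda)^2\cdot(m_{j+1}\circ G\circ\lambda).$$
By Lemmas \ref{pick} and \ref{almost isometry}, the gradient of the logarithm of such a term is at most
$$7au^7+C\eps_1u^2+(1+C\eps_1u^2)\Big(4(1-\kappa)+\tfrac92\kappa\Big),$$
with $\kappa$ evaluated at the image under $\lambda$. The last bracket equals $\frac92-\frac12(1-\kappa)$. By (\ref{slack}), the whole expression is at most $9/2$ if $a$ and $\eps_1$ are small. The bound passes to sums, which proves the claim.

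\smallskip
\emph{Step 3. Escape.} Let $B$ be the union of the two disks $|z\mp7i|<1$, and let $l_j=\mm_j(B)$. By (\ref{rho}), each of these disks contains, in the uniformizing coordinate, a hyperbolic disk of a definite radius within a bounded distance of $i$. Admissibility therefore gives the Harnack inequality
\begin{equation}\label{harnack}
m_j\le C\,l_j\,u^{-9/2}.
\end{equation}
The function $u^{5/2}$ is integrable with respect to the hyperbolic area. So the masses $M_j$ of the measures $\mm_j$ satisfy
$$M_j-M_{j+1}=\int\big(1-e^{-au^7}\big)\,d\mm_j\le a\int u^7d\mm_j\le Ca\,l_j .$$

By (\ref{escape}), an orbit $z_{n-1},\dots,z_0$ meets $B$ at most once. The weights $e^{au^7}$ are at least $1$, and hence
$$\sum_{j<n}l_j\le\int\exp\Big(a\sum_{i<n}u(z_i)^7\Big)\,d\mm_n=M_0 .$$
Together these give $M_0\le M_n+CaM_0$. Fix $a$ so that $Ca\le1/2$. Then $\sum l_j\le2M_n\le C$.

\smallskip
\emph{Step 4.} By (\ref{rho}) and (\ref{harnack}), the Euclidean density of $\mm_j$ on $S_\delta$ is at most $Cl_j|y|^{-13/2}$. Choose $b$ so that $bw\le au^7$. The integral in the statement is then at most
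$$C\int w\,\Phi\,d\mm_j\le Cl_j\int_{S_\delta}\Phi\,dx\,dy .$$
We take $\ell_j=Cl_j$.
\end{proof}

\section{Uniform continuation of the periodic parameters}

If the iteration is thin up to time $n$, then $\eta$ is holomorphic near the curves $\Gamma_j$. Consequently $X_n(x)$ and $\tau_n$ are holomorphic functions on a neighborhood of $\sigma$ in $\cS_\delta$. A dot will denote the derivative in a direction $\dot\sigma\in\cS_\delta$, with $X_0$ held fixed.

\begin{prop}\label{velocity}
If $\eps_1$ is small enough, there is a universal $C_1$ such that under the hypotheses of Lemma \ref{key},
$$\sup_{x\in\RR}|\dot X_n(x)|\le C_1\|\dot\sigma\|,\qquad|\dot\tau_n|\le C_1\|\dot\sigma\| .$$
\end{prop}

\begin{proof}
Let $\psi=\cC\dot\sigma$. Define functions on $\CC$ by $\alpha_0=0$ and
$$A_j=\partial\eta\cdot\alpha_j+\psi,\qquad\alpha_{j+1}(z)=\frac{A_j(g_j(z))-A_j(v_j)}{2z}.$$
By induction, $\alpha_j$ is of class $C^1$, is holomorphic near $\Gamma_j$ and outside $\overline D_5$, and vanishes at $\infty$. There is no pole at $0$, because $A_j$ is holomorphic near $v_j\in\Gamma_j$. Differentiating (\ref{pullback}) gives
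$$\dot X_j=\alpha_j\circ X_j,\qquad\dot\tau_j=A_j(v_j).$$

Let $\mu_j=\db\alpha_j$. It is supported in $\overline D_5$, and $\alpha_j=\cC\mu_j$. H\"older's inequality and the Calder\'on--Zygmund theorem give
\begin{equation}\label{cz}
\sup|\alpha_j|+\|\partial\alpha_j\|_{L^4}\le C\|\mu_j\|_{L^4}.
\end{equation}
It is therefore enough to bound $\|\mu_n\|_{L^4}$.

By the chain rule, $|\mu_{j+1}(z)|$ is the value at $g_j(z)$ of
$$\frac{|\partial\eta\cdot\db A_j-\sigma\cdot\partial A_j|}{|\partial\eta|^2-|\sigma|^2},\qquad\text{where}\quad\db A_j=\partial\eta\cdot\mu_j+\partial\sigma\cdot\alpha_j+\dot\sigma .$$
We have $|\sigma|+|\partial\sigma|\le C\eps_1w$ and $|\dot\sigma|\le C\|\dot\sigma\|w$. Hence
$$|\mu_{j+1}|\le\Big((1+C\eps_1w)\,|\mu_j|+Cw\,\Phi_j\Big)\circ g_j,$$
where
$$\Phi_j=\eps_1\big(|\alpha_j|+|\partial\alpha_j|\big)+\|\dot\sigma\| .$$
Iterating this, and taking $\eps_1$ so small that $C\eps_1\le b/8$, we obtain
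$$|\mu_n(z)|\le C\sum_{j<n}e^{bW_j/8}\,w(z_j)\,\Phi_j(z_j).$$

Since $W_j-W_{j+1}=w(z_j)$, with $W_n=0$, we have
$$\sum_{j<n}w(z_j)\,e^{-bW_j/6}\le\int_0^\infty e^{-br/6}dr=6/b .$$
H\"older's inequality for sums then gives
$$|\mu_n(z)|^4\le C\sum_{j<n}e^{bW_j}\,w(z_j)\,\Phi_j(z_j)^4 .$$
Integrate over $D_5$, and apply Lemma \ref{key} and (\ref{cz}):
$$\|\mu_n\|_{L^4}\le C\max_{j<n}\|\Phi_j\|_{L^4(S_\delta)}\le C\eps_1\max_{j<n}\|\mu_j\|_{L^4}+C\|\dot\sigma\| .$$
The same inequality holds with any smaller index in place of $n$. If $C\eps_1\le1/2$, induction gives $\|\mu_n\|_{L^4}\le2C\|\dot\sigma\|$.
\end{proof}

Fix $\vartheta=\min(\eps_1/2,\,1/(8C_1))$, and consider the convex open set
$$\cD_\delta=\big\{\sigma'+i\sigma''\in\cS_\delta:\ \sigma',\sigma''\text{ real},\ \|\sigma'\|<\eps_1/2,\ \|\sigma''\|<\vartheta\delta\big\}.$$
It does not depend on $c$.

\begin{thm}\label{leaves}
For every $c\in\Theta$, the sequences $\tau_n$ and $X_n|_P$ converge on $\cD_\delta$. Their limits $\tau_c(\sigma)$ and $X$ are holomorphic in $\sigma$ and do not depend on $X_0$. Moreover:
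\begin{itemize}
\item[(I)] $\tau_c(0)=c$, the function $\tau_c$ is real on real sources, and it is $C_1$-Lipschitz;
\item[(II)] the map $g=\eta^{-1}\circ p_{\tau_c(\sigma)}$ satisfies $g\circ X=X\circ p_c$ on $P$, and $X$ is injective with $X(0)=0$;
\item[(III)] if $c\ne c'$, then $\tau_c(\sigma)\ne\tau_{c'}(\sigma)$ for all $\sigma\in\cD_\delta$.
\end{itemize}
\end{thm}

\begin{proof}
Fix $n$, and move along the segment $\sigma'+ir\sigma''$, $0\le r\le1$. At $r=0$ all the curves are real. As long as the iteration stays thin up to time $n$, Proposition \ref{velocity} keeps $\Gamma_0,\dots,\Gamma_n$ in the smaller strip $|y|\le C_1\vartheta\delta\le\delta/8$. By continuity the iteration is thin along the whole segment. So $\tau_n$ and $X_n(x)$ are holomorphic and $C_1$-Lipschitz on $\cD_\delta$ for all $n$. By (\ref{escape}), $\tau_n$ and $X_n|_P$ are uniformly bounded.

By (T2) and the Lipschitz bound, for large $n$ and small $\sigma$ the configuration $X_n|_P$ lies in a prescribed neighborhood of the identity. In such a neighborhood, (\ref{pullback}) is a small holomorphic perturbation of a map with a hyperbolic attracting fixed point. Hence for $\sigma$ in a neighborhood of $0$, which may depend on $c$, $\delta$ and $X_0$, the sequence converges to the continuation of that fixed point. Vitali's theorem, applied on complex lines through $0$, extends the convergence to all of $\cD_\delta$. The identity theorem shows that the limit does not depend on $X_0$. This proves (I), and the relation in (II) is the limit of (\ref{pullback}).

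For distinct $x,x'\in P$, the functions $X_n(x)-X_n(x')$ do not vanish on $\cD_\delta$. Their limit is nonzero at $\sigma=0$. By Hurwitz's theorem, $X$ is injective for every $\sigma\in\cD_\delta$.

Finally, consider the path
$$r\mapsto\eta_{r\sigma}^{-1}\circ p_{\tau_c(r\sigma)},\qquad0\le r\le1 .$$
It is a continuous family of branched coverings of the sphere, whose critical cycle moves continuously and keeps its period. So its endpoint $g$ is Thurston equivalent to its starting point $p_c$. If $\tau_c(\sigma)=\tau_{c'}(\sigma)$, then the same $g$ is also equivalent to $p_{c'}$, and $c=c'$ by (T1).
\end{proof}

Let $\cD_\RR$ be the closure, in the norm $\|\cdot\|$, of the set of real sources in $\bigcup_\delta\cD_\delta$. The Lipschitz bounds are uniform in $n$ and $\delta$. Hence the iteration converges on $\cD_\RR$ as well, to a limit independent of $X_0$. There (I) holds, and so does the relation $g\circ X=X\circ p_c$.

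\begin{lem}\label{unique}
Let $\sigma\in\cD_\RR$ and $\tau\in\RR$. If the critical point of $f=\eta^{-1}\circ p_\tau$ is periodic, then $f$ has the kneading sequence of $p_c$ for some $c\in\Theta$, and $\tau=\tau_c(\sigma)$.
\end{lem}

\begin{proof}
The quadratic family is full \cite{dMvS}, so such a $c$ exists, and the two critical cycles are ordered in the same way. Let $M$ be the largest modulus on the cycle of $f$. Since $x^2=\eta(f(x))-\eta(f(0))$, we have $M^2\le2M+C\eps_1$, so $M<3$. We may thus choose $X_0$ with $X_0(p_c^k(0))=f^k(0)$ for all $k$. With this choice $X_n|_P=X_0|_P$ and $\tau_n=\tau$ for all $n$.
\end{proof}

\section{Quasisymmetry of the parameter correspondence}

\begin{proof}[Proof of Theorem \ref{rigidity}]
We may assume that $\eps>0$.

\smallskip
\emph{Step 1. Approximation.} Let $\delta_j=2^{-j}$. Let $\chi$ be a smooth function which vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Set $\sigma^0_t=0$, and for $j\ge1$,
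$$\sigma^j_t(z)=\chi\Big(\frac{|y|}{\delta_j}\Big)\cdot\frac1{\delta_j\sqrt\pi}\int_\RR e^{-(t-r)^2/\delta_j^2}\,\sigma_r(z)\,dr .$$
This is an entire function of $t$ with values in $\cS_{\delta_j}$, and it is real for real $t$.

Fix $j\ge0$, and write $\delta=\delta_{j+1}$ and $\Delta_t=\sigma_t^{j+1}-\sigma_t^j$. For $|\Im t|\le\delta$ we have
\begin{equation}\label{approx}
\|\sigma_t^j\|+\|\partial_t\sigma_t^j\|\le C\eps,\qquad\|\Delta_t\|\le C\eps\delta^2 .
\end{equation}
The first bound is immediate from (\ref{decay}). For the second, the Gaussian convolution reproduces affine functions of $t$. So both convolutions agree with the first order Taylor polynomial of $\sigma_r$ at $r=\Re t$, up to an error $O(\eps\delta^2)$. The change of the cutoff takes place where $|y|\le4\delta$, and there (\ref{decay}) has two powers of $|y|$ to spare. In particular, for real $t$ we have $\sigma_t^j\to\sigma_t$, and $\sigma_t\in\cD_\RR$.

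For $c\in\Theta$, the map $t\mapsto\tau_c(\sigma_t^j)$ is a contraction of $\RR$ by a factor $C\eps$. Let $t_c^j$ be its fixed point. Then $t^0_c=c$. As $j\to\infty$, the points $t_c^j$ converge to the unique real solution $t_c$ of
\begin{equation}\label{tc}
t=\tau_c(\sigma_t).
\end{equation}
Moreover, $|t_c^j-c|\le C\eps$ for all $j$.

\smallskip
\emph{Step 2. A holomorphic motion.} Let $A$ be a large universal constant, and let $\rho=1/(A\eps\delta)$. For $|s|<\rho$ and $t$ in the strip $\Sigma=\{|\Im t|\le\delta/2\}$, put
$$\sigma_{s,t}=\sigma_t^j+s\Delta_t\in\cS_\delta .$$
By (\ref{approx}) and Cauchy's estimate,
$$\|\sigma_{s,t}-\sigma^j_{\Re t}\|\le C(\eps+A^{-1})\,\delta,\qquad\|\partial_t\sigma_{s,t}\|\le C(\eps+A^{-1}).$$
Choose first $A$ large, and then $\eps_0$ small. Then $\rho>6$ and $\sigma_{s,t}\in\cD_\delta$. By Theorem \ref{leaves}(I), the map $t\mapsto\tau_c(\sigma_{s,t})$ sends $\Sigma$ into its interior and contracts distances by a factor $1/2$.

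Its fixed point $t_c(s)$ depends holomorphically on $s\in D_\rho$. It satisfies
$$t_c(0)=t_c^j,\qquad t_c(1)=t_c^{j+1},\qquad t_c(\bar s)=\overline{t_c(s)}.$$
If $t_c(s)=t_{c'}(s)$, then $\tau_c$ and $\tau_{c'}$ agree at a point of $\cD_\delta$, and $c=c'$ by Theorem \ref{leaves}(III). We have thus obtained a holomorphic motion of the set $\{t_c^j:c\in\Theta\}$ over $D_\rho$.

By the theorem of Bers and Royden \cite{BR}, it has a canonical extension to a holomorphic motion of $\CC$ over $D_{\rho/3}$. Being canonical, the extension is real-symmetric for real $s$. At $s=1$ it gives a real-symmetric quasiconformal map $k_j$ with $k_j(t_c^j)=t_c^{j+1}$, whose dilatation is at most
$$\frac{\rho/3+1}{\rho/3-1}\le1+C\eps2^{-j}.$$

\smallskip
\emph{Step 3. The limit.} The compositions $k_{j-1}\circ\dots\circ k_0$ are $(1+C\eps)$-quasiconformal and send each $c\in\Theta$ to $t_c^j$. They move the points $0,-1\in\Theta$ by at most $C\eps$, so they form a compact family of homeomorphisms. A limit map restricts to a $(1+C\eps)$-quasisymmetric map $h$ with $h(c)=t_c$ for all $c\in\Theta$.

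Suppose that the critical point of $f_t$ is periodic. By Lemma \ref{unique}, $f_t$ has the kneading sequence of some $p_c$, $c\in\Theta$, and $t$ solves (\ref{tc}). Hence $t=h(c)$.

Conversely, let $t=h(c)$ with $c\in\Theta$. The relation $f_t\circ X=X\circ p_c$ shows that the critical point of $f_t$ is periodic. By the previous paragraph, $f_t$ has the kneading sequence of some $p_{c'}$ with $t=h(c')$. Since $h$ is injective, $c'=c$. This proves (I), and (II) for $c\in\Theta$.

If $c\in\overline\Theta\setminus\Theta$, then neither the critical orbit of $p_c$ nor that of $f_{h(c)}$ returns to $0$. So the signs of their points are limits of the signs at nearby points of $\Theta$, and (II) follows. Undoing the change of parameter in Lemma \ref{normal form} multiplies the quasisymmetry constant by at most $1+C\eps$.
\end{proof}

\section{The dynamics at typical parameters}

We use three known results.
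\begin{itemize}
\item[(a)] Hyperbolic parameters are dense in the real quadratic family \cite{GS,L1}.
\item[(b)] Let $N$ be the set of $c\in[-2,1/4]$ for which $p_c$ is neither hyperbolic nor Collet--Eckmann. Then $h(N)$ has zero Lebesgue measure for every quasisymmetric map $h$. This is the quasisymmetrically robust form of the theorems of \cite{L2,AM1}, due to Avila and Moreira \cite{AM2}; see the appendix there.
\item[(c)] Among unimodal maps with negative Schwarzian derivative and a non-flat critical point, the Collet--Eckmann condition is invariant under topological conjugacy \cite{NP}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
The assertion is not affected by the changes of coordinates in Lemma \ref{normal form}. By (\ref{nf}), the Schwarzian derivative of $f_t$ on $[-3,3]$ is $O(\eps x^2)-3/(2x^2)$, which is negative.

First let $t=h(c)$ with $c\in\overline\Theta$. The hyperbolic parameters in $\overline\Theta$ are those of $\Theta$, and there are countably many of them. By (b), for almost every such $t$ the map $p_c$ is Collet--Eckmann. By Theorem \ref{rigidity}(II), the map $f_t$ has the same kneading sequence, which is not periodic. Unimodal maps with negative Schwarzian derivative which share a non-periodic kneading sequence are topologically conjugate on their invariant intervals \cite{dMvS}. By (c), $f_t$ is Collet--Eckmann.

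Now let $t\in h(J)$, where $J$ is a component of $\RR\setminus\overline\Theta$. By Theorem \ref{rigidity}(I), the kneading sequence is constant on $h(J)$.

Suppose that $J\ne(-\infty,-2)$. By (a), $J$ contains a hyperbolic parameter. The hyperbolic interval around this parameter meets $\overline\Theta$ only at its center. That center is therefore an endpoint $c\in\Theta$ of $J$. For $t$ near $h(c)$ the kneading sequence of $f_t$ is periodic, so it is periodic on all of $h(J)$. A bounded critical orbit with a periodic kneading sequence converges to a periodic orbit \cite{dMvS}.

Finally, if $t<h(-2)$, then $f_t$ has the kneading sequence of $p_{-2}$. The points $f_t^k(0)$, $k\ge2$, are positive, and so form a monotone sequence. The only positive fixed point is repelling. Hence the critical orbit either escapes or lands on this point, and in the latter case $f_t$ is Collet--Eckmann.
\end{proof}

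\section{Concluding remarks}

We have not tried to minimize the smoothness. Much of it is spent on the normal form and on the extension to the plane. The essential loss is the exponent in (\ref{harnack}), which comes from Koebe's theorem.

\medskip
\noindent
{\bf Question.} {\sl Does Theorem \ref{rigidity} hold for $C^3$-small perturbations?}

\medskip
The map $h$ is dynamically meaningful only on $\overline\Theta$, and we have not followed the multipliers of the cycles inside the complementary intervals. This is why neutral cycles are allowed in Theorem \ref{dichotomy}. We expect that they occur only at countably many parameters.

Closeness to a polynomial was used to make the inverse branches contract the hyperbolic metric on the whole of $\Omega_j^\pm$. It was used again to absorb the term containing $\partial\alpha_j$ in Proposition \ref{velocity}. Some hypothesis is necessary, since a general smooth family can be tangent to a topological class, or can stay inside one.

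\medskip
\noindent
{\bf Question.} {\sl Is the parameter correspondence locally quasisymmetric for every smooth family with negative Schwarzian derivative which is transversal to the topological classes?}

\medskip
Lastly, our argument needs the non-holomorphic part of the map to fade at small scales. A critical point of non-integer order, the problem raised at the end of \cite{KY}, contributes equally at all scales, and lies outside the reach of this method.

\end{document}
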